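\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\setlist[enumerate]{label=\normalfont(\roman*), ref=\roman*}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
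\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}

\begin{document}
\title[Fundamental groups of Fano varieties of Picard rank one]{Sharp bounds on the fundamental group of the smooth locus of Fano varieties of Picard rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every $\Q$-factorial log terminal Fano variety of Picard rank one, we bound the order of the fundamental group of the smooth locus explicitly in terms of the dimension and the Gorenstein index. For a toric variety this order is the multiplicity of a fake weighted projective space. In the Gorenstein case, in dimension $d\ge5$, our bound is $9(s_{d-1}-1)^2$, where $(s_i)$ is the Sylvester sequence. This is exactly three times the sharp toric bound. It is attained by a single variety, which is not toric.
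\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}
A \emph{Fano variety} is a normal complex projective variety $X$ with Kawamata log terminal (klt) singularities and ample anticanonical divisor. The fundamental group $\pi_1(X_\reg)$ of its smooth locus is finite~\cite{Bra21}. Fake weighted projective spaces are the toric examples among the $\Q$-factorial Fano varieties of Picard rank one. For them the order of $\pi_1(X_\reg)$ is known as the multiplicity, and Averkov, Kasprzyk, Lehmann and Nill~\cite{AKLN} determined its maximum when the singularities are canonical. In~\S\ref{sec:proof} we solve the Gorenstein case of this problem in every dimension $d\ge4$, with no toric hypothesis:

\begin{theorem}\label{main}
Let $X$ be a $\Q$-factorial Gorenstein Fano variety of Picard rank one and dimension $d\ge2$.
\begin{enumerate}
\item If $d\le4$ then
\[
|\pi_1(X_\reg)|\le(d+1)^d,
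\]
and this bound is attained for $d=2$ and $d=4$.
\item If $d\ge5$ then
\[
|\pi_1(X_\reg)|\le9(s_{d-1}-1)^2 .
\]
Equality holds for exactly one $X$. It is the quotient of
$\P\left(\frac{3(s_{d-1}-1)}{s_1},\ldots,\frac{3(s_{d-1}-1)}{s_{d-2}},1,1,1\right)$ by a non-abelian group.
\end{enumerate}
\end{theorem}

Here $s_1,s_2,s_3,s_4,\ldots=2,3,7,43,\ldots$ is the Sylvester sequence. More generally, let $g$ be the \emph{Gorenstein index} of $X$, the least positive integer such that $gK_X$ is Cartier. Put
\[
t_1:=g,\qquad t_{i+1}:=t_i(t_i+1),\qquad s_i:=t_i+1 .
\]
For $g=1$ this agrees with the previous notation. The inequalities in Theorem~\ref{main} are the case $g=1$ of the following result.

\begin{theorem}\label{main-index}
Let $X$ be a $\Q$-factorial Fano variety of Picard rank one, dimension $d\ge2$ and Gorenstein index $g$.
\begin{enumerate}
\item\label{index:small} If $d=2$, or $d=3$ and $g\le4$, or $d=4$ and $g=1$, then
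\[
|\pi_1(X_\reg)|\le(d+1)^dg^{d-1}.
\]
\item\label{index:large} In all other cases
\[
|\pi_1(X_\reg)|\le\frac{9t_{d-1}^2}{g}.
\]
This bound is attained whenever every prime factor of $g$ is congruent to $1$ modulo $3$.
\end{enumerate}
\end{theorem}

The extremal varieties are constructed in Examples~\ref{ex:main} and~\ref{ex:four}. Theorem~\ref{equality} describes what happens when equality holds in~\eqref{index:large}.

\section{Background}\label{sec:background}
\subsection{The universal quasi-\'etale cover}
A finite surjective morphism of normal varieties is \emph{quasi-\'etale} if it is \'etale in codimension one. Let $X$ be a Fano variety and $G:=\pi_1(X_\reg)$. Since $G$ is finite, the universal cover of $X_\reg$ extends to a quasi-\'etale Galois cover
\[
f\colon Y\to X=Y/G .
\]
The variety $Y$ is again Fano, $K_Y=f^*K_X$, and $Y_\reg$ is simply connected. In particular $\Cl(Y)$ is torsion-free. Even when $X$ is $\Q$-factorial of Picard rank one, $Y$ need have neither property.

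The torsion subgroup of $\Cl(X)$ is the character group of $G$. We call its order the \emph{multiplicity} $\mult X$. If $X$ is a fake weighted projective space then $Y$ is a weighted projective space and $G$ is abelian, so $\mult X=|G|$.

We will use the following identities, which are immediate by induction:
\begin{equation}\label{eq:sylvester}
t_{k+1}=g\,s_1\cdots s_k,\qquad\frac1g=\frac1{s_1}+\cdots+\frac1{s_k}+\frac1{t_{k+1}}.
\end{equation}
The first shows that $g,s_1,s_2,\ldots$ are pairwise coprime.

\subsection{Bounds in the toric case}
Our starting point is the following result, in which the $s_i$ are the Sylvester numbers.

\begin{theorem}[{\cite[Theorem~1.1]{AKLN}}]\label{thm:AKLN}
A fake weighted projective space $X$ of dimension $d\ge5$ with canonical singularities satisfies $\mult X\le3(s_{d-1}-1)^2$. Exactly one such $X$ attains the bound, and it is Gorenstein.
\end{theorem}

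The corresponding maxima for $d=2,3,4$ are $3$, $16$ and $128$. For fake weighted projective spaces of Gorenstein index $g$, B\"auerle~\cite[Theorem~1.2]{Bae23} proved the bound $3t_{d-1}^2/g$, apart from a few exceptions in low dimension.

Both proofs pass through the compact set $\cX^n_g$ of all $x\in\R^n$, where $n=d+1$, such that
\begin{gather}
x_1\ge\cdots\ge x_n\ge0,\qquad x_1+\cdots+x_n=1/g,\label{eq:ordered}\\
x_1\cdots x_j\le g\,(x_{j+1}+\cdots+x_n)\quad\text{for }1\le j\le n-1.\label{eq:ps}
\end{gather}
The rescaled weights of $X$ lie in this set (with $g=1$ in the canonical case, by~\cite{Ave12}), and the multiplicity is bounded by a function of the weights. What remains is an optimisation problem of the type introduced by Izhboldin and Kurliandchik~\cite{IK95} and developed in~\cite{AKN15}.

\subsection{Bounds beyond the toric case}
Fano varieties of fixed dimension and Gorenstein index form a bounded family~\cite{HMX14}. Applied to $Y$, this shows that $|G|$ is bounded in terms of $d$ and $g$, but it gives no explicit bound. The value $9$ for Gorenstein surfaces is known from the classification in~\cite{MZ88}. We know of no earlier explicit bound for $|G|$ that is valid in all dimensions.

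A general Fano variety has no weights. In their place we use the Harder--Narasimhan slopes of the tangent sheaf of $Y$. Proposition~\ref{prop:weights} shows that, after a small modification, these slopes give a point of $\cX^n_g$ that controls $|G|$.

The closest earlier work concerns the anticanonical degree. Lyu and Zhang~\cite{LZ26} bound spaces of sections by means of the jet filtration when the tangent bundle is semistable. Bie and Yu~\cite{BY26} extend this to an estimate involving all Harder--Narasimhan slopes. They combine it with the integrality of intersection numbers on the leaves of a foliation to find the largest degree of a $\Q$-factorial Gorenstein Fano fourfold of Picard rank one. Their use of leaves builds on~\cite{AD14,LL23,JLL25}. We use both ideas. The general jet estimate in~\cite{BY26} carries a factor $(1+1/d)^d$ and is not an equality for our extremal varieties. Lemmas~\ref{lem:leaf} and~\ref{lem:volume} are refinements that are equalities there. The first is also a quantitative form of the algebraicity argument of Bost~\cite{Bos01} and Bogomolov--McQuillan~\cite{BM16}.

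\subsection{Two examples}
We write $\bmu_m$ for the group of $m$-th roots of unity.

\begin{example}\label{ex:main}
Suppose that every prime factor of $g$ is congruent to $1$ modulo $3$; this includes $g=1$. Choose $a\in\Z$ with $a^2+a+1\equiv0\pmod g$. Let $d\ge3$, or let $d=2$ and $g=1$. Put $k:=d-2$, $t:=t_{d-1}$ and
\[
Y_{d,g}:=\P\left(\frac{3t}{s_1},\ldots,\frac{3t}{s_k},1,1,1\right),
\]
with coordinates $y_1,\ldots,y_k,u_1,u_2,u_3$. By~\eqref{eq:sylvester} the weights sum to $3t/g$. Thus $\cO(-gK)=\cO(3t)$, and $Y_{d,g}$ has Gorenstein index $g$. The group
\[
A:=\left\{\zeta\in\bmu_{3t}^3\;\middle|\;(\zeta_1\zeta_2\zeta_3)^t=1,\ (\zeta_1\zeta_2^a\zeta_3^{a^2})^{3t/g}=1\right\}
\]
has order $9t^3/g$, contains the scalars $\bmu_{3t}$, and is normalised by the cyclic permutation $\sigma$. Let $\Gamma:=A\rtimes\langle\sigma\rangle\subset\GL_3(\C)$. Every $\gamma\in\Gamma$ satisfies $(\det\gamma)^t=1$. It also satisfies $\gamma^{3t}=1$, because $\gamma^3$ is the scalar $\det\gamma$ when $\gamma\notin A$.

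Let $\gamma$ act on $u$ in the given way, and on $y_i$ by the inverse of the $\bmu_{s_i}$-component of $\det\gamma\in\bmu_t=\bmu_g\times\prod\bmu_{s_i}$. Then the determinant of $\gamma$ on $\C^{d+1}$ lies in $\bmu_g$, and the scalars $\bmu_{3t}$ act through the weighted $\C^*$-action. Hence $G:=\Gamma/\bmu_{3t}$ acts faithfully on $Y_{d,g}$, and $|G|=9t^2/g$. Set
\[
X_{d,g}:=Y_{d,g}/G .
\]

Suppose that $\gamma p=\lambda\cdot p$, where $0\ne p\in\C^{d+1}$ and $\lambda\in\C^*$ acts with the given weights. Looking at a non-zero $y_i$, or at $u$ if it is non-zero, we find that $\lambda^{3t}=1$. This has two consequences.

First, stabilisers act trivially on the fibres of $\cO(3t)$. Since the determinants lie in $\bmu_g$, the action on $\cO(3t)$ is the natural action on $\cO(-gK)$. So this line bundle descends to $X_{d,g}$.

Second, a non-trivial element of $G$ that fixes a divisor pointwise lifts to a reflection in $\Gamma$. The non-trivial eigenvalue of this reflection lies in $\bmu_g$. As $g$ is coprime to the $s_i$, it is an eigenvalue on $u$. Elements outside $A$ have three distinct eigenvalues on $u$. Elements of $A$ are excluded by the second equation defining $A$, since $a$ and $3t/g$ are coprime to $g$. So $G$ acts freely in codimension one.

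Therefore $X_{d,g}$ is a $\Q$-factorial Fano variety of Picard rank one and Gorenstein index $g$, and its smooth locus has fundamental group $G$. For $d\ge3$ this group is not abelian, so $X_{d,g}$ is not toric.
\end{example}

For $g=1$ and $d\ge5$, the quotient of $Y_{d,1}$ by $A/\bmu_{3t}$ is a Gorenstein fake weighted projective space of multiplicity $3t^2$. Thus $X_{d,1}$ is the quotient of the extremal variety of Theorem~\ref{thm:AKLN} by a group of order three.

\begin{example}\label{ex:four}
Let $\Gamma\subset\SL_5(\C)$ be generated by $\bmu_5^5\cap\SL_5(\C)$ and the cyclic permutation of the coordinates. It has order $5^5$ and exponent $5$. As above, $G:=\Gamma/\bmu_5$ acts on $\P^4$ freely in codimension one, and $\P^4/G$ is Gorenstein. Here $|G|=625$.
\end{example}

\subsection{The cases of equality}
In~\S\ref{subsec:equality} we prove the following converse to Example~\ref{ex:main}.

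\begin{theorem}\label{equality}
Suppose that $X$ attains the bound in Theorem~\ref{main-index}\eqref{index:large}. Then the universal quasi-\'etale cover of $X$ is
\[
\P\left(\frac{3t_{d-1}}{s_1},\ldots,\frac{3t_{d-1}}{s_{d-2}},1,1,1\right).
\]
If moreover $g=1$, then $X\cong X_{d,1}$.
\end{theorem}

\subsection{A remark on the multiplicity}
Since the extremal group in Theorem~\ref{main} is not abelian, we obtain:

\begin{corollary}
A $\Q$-factorial Gorenstein Fano variety $X$ of Picard rank one and dimension $d\ge5$ satisfies $\mult X<9(s_{d-1}-1)^2$.
\end{corollary}

By Theorem~\ref{thm:AKLN} this is optimal up to a factor of three. We do not determine the exact maximum.

\begin{question}
Is the largest multiplicity of such a variety equal to $3(s_{d-1}-1)^2$ for all large $d$?
\end{question}

Our proof uses both Picard rank one and the Gorenstein index. It says nothing about higher Picard rank. Nor does it give a bound for canonical singularities that is independent of $g$, as Theorem~\ref{thm:AKLN} does in the toric case.

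\section{Proof of Theorems~\ref{main}, \ref{main-index} and~\ref{equality}}\label{sec:proof}
In view of Examples~\ref{ex:main} and~\ref{ex:four}, it remains to prove the inequalities in Theorem~\ref{main-index}, and Theorem~\ref{equality}. Let $X$ be as in Theorem~\ref{main-index} and let $f\colon Y\to X=Y/G$ be its universal quasi-\'etale cover. Put $n:=d+1$ and $L:=-gK_Y$, an ample Cartier divisor, and let $V_m:=H^0(Y,L^m)$.

We work with sheaves on open subsets of $Y_\reg$ whose complement in $Y$ has codimension at least two. For such a sheaf $\cG$ we set
\[
\deg\cG:=\frac{c_1(\cG)\cdot L^{d-1}}{L^d}.
\]
Thus $\deg L=1$ and $\deg T_Y=1/g$. Slopes and semistability refer to this degree. Tensor products and symmetric powers of semistable sheaves are semistable, modulo torsion~\cite[Theorem~3.1.4 and Corollary~3.2.10]{HL10}.

If the class of a Weil divisor $D$ on $Y$ is $G$-invariant, then $|G|D\sim f^*f_*D$. Since $X$ is a $\Q$-factorial Fano variety of Picard rank one, it follows that
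\begin{equation}\label{eq:proportional}
D\sim_\Q(\deg D)\,L .
\end{equation}

\subsection{The Harder--Narasimhan foliations}
Let $\mu_1\ge\cdots\ge\mu_d$ be the Harder--Narasimhan slopes of $T_Y$, each repeated according to the rank of the corresponding quotient. The filtration is $G$-invariant, because it is unique. Let $Y^\circ\subset Y_\reg$ be the open set on which its quotients are locally free.

A \emph{flat $\cF$-connection} on a sheaf is a flat connection that is defined only in the directions of a foliation $\cF$.

\begin{lemma}\label{lem:positive}
We have $\mu_d>0$. Every proper term $\cF$ of the Harder--Narasimhan filtration of $T_Y$ is a foliation, and $L$ has a flat $\cF$-connection on $Y^\circ$.
\end{lemma}

\begin{proof}
If $T_Y$ is semistable there is nothing to prove. Otherwise let $\cN$ be the last quotient, of rank $e<d$. Then $\det\cN^*$ is a subsheaf of the sheaf of reflexive $e$-forms, and~\eqref{eq:proportional} applies to it. If $\mu_d<0$ it is ample. This contradicts Bogomolov--Sommese vanishing, by which its Iitaka dimension is at most $e$~\cite[Theorem~7.2]{GKKP11}. If $\mu_d=0$ it is trivial, because $\Cl(Y)$ is torsion-free. But $Y$ is klt and rationally connected~\cite{Zha06}, so it has no non-zero reflexive $e$-forms~\cite[Theorem~5.1]{GKKP11}. Hence $\mu_d>0$.

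Let $\cF$ have rank $j$, where $0<j<d$. The Lie bracket induces an $\cO$-linear map $\cF\otimes\cF\to T_Y/\cF$, which vanishes because $2\mu_j>\mu_{j+1}$. So $\cF$ is a foliation. The bracket also defines Bott's flat $\cF$-connection on $T_Y/\cF$, and hence one on $\det(T_Y/\cF)$. This line bundle has positive degree, so by~\eqref{eq:proportional} it shares a positive power with $L$. A flat $\cF$-connection on a positive power of a line bundle induces one on the bundle itself.
\end{proof}

Fix such a term $\cF$, of rank $j\ge0$. For $a\in\Z_{\ge0}^j$ write $a\cdot\mu:=a_1\mu_1+\cdots+a_j\mu_j$. Put $x_+:=\max\{x,0\}$. Comparison with an integral shows that, for fixed $e\ge1$ and real $m\to\infty$,
\begin{equation}\label{eq:asymptotic}
\sum_{a\in\Z^j_{\ge0}}(m-a\cdot\mu)_+^e=\left(\frac{e!}{(j+e)!\,\mu_1\cdots\mu_j}+o(1)\right)m^{j+e}.
\end{equation}

For $p\in Y^\circ$ let $\Lambda_p$ be the analytic germ of the leaf through $p$. Let $\cJ_N$ be the vector bundle on $Y^\circ$ whose fibre at $p$ consists of the $N$-jets of functions on $\Lambda_p$. It is algebraic, being dual to the sheaf of differential operators of order at most $N$ generated by $\cF$. The connection identifies $L|_{\Lambda_p}$ with the trivial bundle with fibre $L_p$. Taking jets along leaves therefore gives $\cO$-linear maps
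\begin{equation}\label{eq:jets}
V_i\otimes L^{-i}\to\cJ_N .
\end{equation}

\begin{lemma}\label{lem:subsheaf}
Let $\cW\subset\cJ_N\otimes L^m$ be a subsheaf of rank $\rho$. Then $\deg\cW$ is at most the sum of the $\rho$ largest terms of the family $(m-a\cdot\mu)_{a\in\Z^j_{\ge0}}$.
\end{lemma}

\begin{proof}
The order of vanishing filters $\cJ_N$, with quotients $\Sym^i\cF^*$ for $0\le i\le N$. Refine this using the Harder--Narasimhan filtration of $\cF$. We obtain a filtration of $\cJ_N\otimes L^m$ with semistable quotients. Their slopes, repeated according to rank, are the numbers $m-a\cdot\mu$ with $a_1+\cdots+a_j\le N$. Each quotient of the induced filtration of $\cW$ embeds in the corresponding semistable sheaf, and so has no larger rank and no larger slope.
\end{proof}

\subsection{The degree of a leaf}
In this subsection $0<j<d$. We bound the degree of a leaf of $\cF$ from above and from below.

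\begin{lemma}\label{lem:leaf}
For $p\in Y^\circ$, the Zariski closure $F\subset Y$ of $\Lambda_p$ has dimension $j$, and
\[
L^j\cdot F\le\frac1{\mu_1\cdots\mu_j}.
\]
\end{lemma}

\begin{proof}
Fix $m$. Choose $N$ so large that, for all $i\le m$, an element of $V_i$ with zero $N$-jet on $\Lambda_p$ vanishes on $F$. Let $\cW_i\subset\cJ_N$ be the sum of the images of the maps~\eqref{eq:jets} in degrees $0,\ldots,i$. Put $\rho_i:=\rk\cW_i$ and $\rho_{-1}:=0$. The generic rank of a bundle map is at least its rank at $p$, so $\rho_i\ge\dim(V_i|_F)$.

The sheaf $\cW_i/\cW_{i-1}$ is a quotient of $V_i\otimes L^{-i}$, so its degree is at least $-i(\rho_i-\rho_{i-1})$. Together with Lemma~\ref{lem:subsheaf} this gives
\[
\sum_{i=0}^{m-1}\dim(V_i|_F)\le\sum_{i=0}^{m}(m-i)(\rho_i-\rho_{i-1})\le\deg(\cW_m\otimes L^m)\le\sum_{a\in\Z^j_{\ge0}}(m-a\cdot\mu)_+ .
\]
Let $\kappa:=\dim F\ge j$. As $m\to\infty$, the left-hand side is asymptotic to $(L^\kappa\cdot F)\,m^{\kappa+1}/(\kappa+1)!$. Both claims follow from~\eqref{eq:asymptotic} with $e=1$.
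\end{proof}

The next lemma is a version of the comparison between discrepancies and the boundary of a leaf used in~\cite{LL23,JLL25,BY26}. We give a direct proof.

\begin{lemma}\label{lem:integral}
If $F$ is the closure of a general leaf of $\cF$, then
\[
(\mu_{j+1}+\cdots+\mu_d)\,(L^j\cdot F)\ge\frac1g .
\]
\end{lemma}

\begin{proof}
Since the leaves are algebraic, there is a dominant rational map $Y\dashrightarrow Z$ to a projective variety whose general fibres are the closures of leaves~\cite[Lemma~3.9]{AD14}. Let $U$ be the normalisation of the closure of its graph. Then $U\to Y\times Z$ is finite and $\nu\colon U\to Y$ is birational. A general fibre $\widetilde F$ of $U\to Z$ maps birationally onto $F$.

Let $\omega$ be the pullback of a non-zero rational form of top degree on $Z$. It is a rational section of $\det(T_Y/\cF)^*$. Let $-D$ be its divisor on $Y$. By~\eqref{eq:proportional} we have $D\sim_\Q(\mu_{j+1}+\cdots+\mu_d)L$. Hence
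\begin{equation}\label{eq:horizontal}
0<(\mu_{j+1}+\cdots+\mu_d)\,(L^j\cdot F)=\sum_Ec_E\;(\nu^*L)^{j-1}\cdot(E\cap\widetilde F),
\end{equation}
where $E$ runs over the prime divisors of $U$ that dominate $Z$, and $c_E$ is the coefficient of $E$ in $\nu^*D$. The intersection numbers on the right are non-negative integers. The map $U\to Z$ is smooth at a general point of each such $E$. So $c_E=0$ unless $E$ is $\nu$-exceptional.

Let $E$ be exceptional, with log discrepancy $A_E$ over $Y$. This is a positive multiple of $1/g$. By~\eqref{eq:horizontal} it suffices to prove that
\begin{equation}\label{eq:claim}
c_E\ge A_E .
\end{equation}

Replace $Y$ by a small affine neighbourhood of a general point of $\nu(E)$, and then by a quasi-\'etale cover on which $K_Y$ and $D$ are principal. Replace $U$ by its normalisation in the new function field, and $E$ by a divisor above it. Both sides of~\eqref{eq:claim} are multiplied by the ramification index, so nothing is lost. Let $\Omega$ generate the canonical sheaf of $Y$, and let $D=\operatorname{div}\psi$. Then $\psi\omega$ is a regular form on $Y_\reg$, and $c_E=\ord_E\psi$.

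As $U\to Y\times Z$ is finite and $\dim E=\dim Z+j-1$, there are $w_1,\ldots,w_{j-1}\in\cO(Y)$ such that the induced map $E\to Z\times\mathbb A^{j-1}$ is generically finite. Define a derivation $\xi$ of the function field by
\[
\psi\omega\wedge dw_1\wedge\cdots\wedge dw_{j-1}\wedge d\varphi=\xi(\varphi)\,\Omega .
\]
Let $\tau$ be a local equation of $E$. The form $\omega\wedge dw_1\wedge\cdots\wedge dw_{j-1}\wedge d\tau$ has order zero along $E$, and $\Omega$ has order $A_E-1$. So
\begin{equation}\label{eq:order}
\ord_E\xi(\tau)=c_E-A_E+1 .
\end{equation}

The derivation $\xi$ preserves $\cO(Y)$ and annihilates $\C(Z)$. For an affine open set $Z_0\subset Z$ it therefore preserves the ring generated by $\cO(Y)$ and $\cO(Z_0)$. By Seidenberg's theorem~\cite{Sei66} it preserves the integral closure of this ring, and hence the local ring $\cO_{U,E}$.

Consider the $\cO_{U,E}$-module generated by the forms $d\varphi_1\wedge\cdots\wedge d\varphi_d$ with $\varphi_i\in\cO(Y)$. It is generated by $\tau^b\Omega_U$, where $\Omega_U$ is a local generator of the canonical sheaf of $U$. Here $b\ge1$, because $\nu$ contracts $E$. The module is stable under the Lie derivative along $\xi$. Hence $b\tau^{b-1}\xi(\tau)$ is divisible by $\tau^b$, so $\ord_E\xi(\tau)\ge1$. By~\eqref{eq:order} this proves~\eqref{eq:claim}.
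\end{proof}

\subsection{The degree of the cover}
From now on $\cF$ is the largest proper term of the Harder--Narasimhan filtration of $T_Y$; it is zero if $T_Y$ is semistable. Let $k:=\rk\cF$. The quotient $\cN:=T_Y/\cF$ is semistable, of rank $e:=d-k\ge1$ and slope $\mu_d$. Put
\[
z:=\frac{\deg\cN}{e+1}=\frac{e\mu_d}{e+1}.
\]

\begin{lemma}\label{lem:flat}
Let $\cG$ be a semistable sheaf of rank $\rho$ and slope $s\ge0$ with a flat $\cF$-connection. Every finite-dimensional space $V$ of flat sections of $\cG$ satisfies
\[
\dim V\le\frac\rho{e!}\left(\frac sz+e+1\right)^e .
\]
\end{lemma}

\begin{proof}
After removing a set of codimension two, we may assume that $\cG$ is locally free. Let $\cK_i\subset V\otimes\cO$ be the kernel of the map to the bundle of ordinary $(i-1)$-jets of sections of $\cG$. Then $\cK_0=V\otimes\cO$, and $\cK_i=0$ for large $i$. Taking leading terms embeds $\cK_i/\cK_{i+1}$ in $\Sym^i\Omega_Y\otimes\cG$.

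At a general point $p$, the fibre of $\cK_i$ consists of the elements of $V$ that vanish to order at least $i$ at $p$. These sections are flat, so their terms of degree $i$ are annihilated by differentiation in the directions of $\cF_p$. Hence
\[
\cK_i/\cK_{i+1}\subset\Sym^i\cN^*\otimes\cG .
\]
The sheaf on the right is semistable of slope $s-i\mu_d$. With $\rho_i:=\rk(\cK_i/\cK_{i+1})$ we get
\[
\rho_i\le\rho\binom{i+e-1}{e-1},\qquad\sum_i\rho_i=\dim V,\qquad0=\deg\cK_0\le\sum_i\rho_i(s-i\mu_d).
\]
Let $J:=\lfloor s/z\rfloor+1$. The last inequality gives $\sum_ii\rho_i\le\frac{eJ}{e+1}\dim V$. Therefore
\[
\frac J{e+1}\dim V\le\sum_i(J-i)\rho_i\le\rho\sum_{i=0}^{J-1}(J-i)\binom{i+e-1}{e-1}=\rho\binom{J+e}{e+1}.
\]
Thus $\dim V\le\rho\binom{J+e}e\le\rho(J+e)^e/e!$.
\end{proof}

\begin{lemma}\label{lem:volume}
We have
\[
L^d\le\frac1{\mu_1\cdots\mu_k\,z^e}.
\]
\end{lemma}

\begin{proof}
Fix $m$. The kernels of the maps $V_m\otimes\cO\to\cJ_N\otimes L^m$ are saturated and decrease with $N$, so they stabilise. Choose $N$ in the stable range. Let $\cK$ be the kernel and $\cW$ the image.

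A local section $\sum v_l\otimes\varphi_l$ lies in $\cK$ if and only if $\sum\varphi_lP(v_l)=0$ for every composite $P$ of covariant derivatives along $\cF$. Differentiating this equation along a vector field $\xi$ in $\cF$ shows that $\sum v_l\otimes\xi(\varphi_l)$ also lies in $\cK$. So $\cW$ inherits a flat $\cF$-connection, and $V_m$ embeds in its space of flat sections.

Let $\cW'$ be a term of the Harder--Narasimhan filtration of $\cW$. The connection induces an $\cO$-linear map $\cF\otimes\cW'\to\cW/\cW'$. Since the slopes of $\cF$ are positive, every slope of the source exceeds every slope of the target, and the map is zero. Thus each Harder--Narasimhan quotient of $\cW$ has a flat $\cF$-connection. The corresponding quotient of the induced filtration of $V_m$ is a space of flat sections of it.

Let $\sigma_1\ge\cdots\ge\sigma_w$ be the slopes of $\cW$, repeated according to rank. They are non-negative, because $\cW$ is globally generated. Lemma~\ref{lem:flat} gives
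\[
\dim V_m\le\sum_{i=1}^w\Phi(\sigma_i),\qquad\text{where}\quad\Phi(s):=\frac1{e!}\left(\frac sz+e+1\right)_+^e .
\]

Let $\sigma'_1\ge\sigma'_2\ge\cdots$ be the numbers $m-a\cdot\mu$, for $a\in\Z^k_{\ge0}$, in decreasing order. By Lemma~\ref{lem:subsheaf},
\[
\sigma_1+\cdots+\sigma_i\le\sigma'_1+\cdots+\sigma'_i
\]
whenever $i$ is the rank of a term of the filtration of $\cW$. Between consecutive such ranks the left-hand side is linear in $i$ and the right-hand side is concave. So the inequality holds for all $i\le w$. Since $\Phi$ is convex and non-decreasing, the Tomi\'c--Weyl inequality for weak majorisation~\cite{MOA11} gives $\sum_{i\le w}\Phi(\sigma_i)\le\sum_{i\le w}\Phi(\sigma'_i)$. By~\eqref{eq:asymptotic},
\[
\dim V_m\le\sum_{a\in\Z^k_{\ge0}}\Phi(m-a\cdot\mu)=\left(\frac1{\mu_1\cdots\mu_k\,z^e}+o(1)\right)\frac{m^d}{d!}.
\]
Now let $m\to\infty$.
\end{proof}

\subsection{The optimisation problem}
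Put $r:=e+1\ge2$ and
\[
\beta=(\beta_1,\ldots,\beta_n):=(\mu_1,\ldots,\mu_k,\underbrace{z,\ldots,z}_{r}).
\]
This vector plays the role of the weights.

\begin{proposition}\label{prop:weights}
We have $\beta\in\cX^n_g$ and
\begin{equation}\label{eq:key}
|G|\le r\beta_n\,L^d\le\frac{r\beta_n}{\beta_1\cdots\beta_{n-1}}.
\end{equation}
\end{proposition}

\begin{proof}
Condition~\eqref{eq:ordered} holds because $rz=\deg\cN$ and $0<z<\mu_d$. If $\beta_j=\beta_{j+1}$ then~\eqref{eq:ps} holds for $j$, since $\beta_1\cdots\beta_j\le\beta_j$. Otherwise $j\le k$, and $j$ is the rank of a term of the Harder--Narasimhan filtration. Let $F$ be the closure of a general leaf of that term. Lemmas~\ref{lem:leaf} and~\ref{lem:integral} give
\[
\beta_1\cdots\beta_j\le\frac1{L^j\cdot F}\le g\,(\beta_{j+1}+\cdots+\beta_n).
\]

The foliation $\cF$ is $G$-invariant and $f$ is quasi-\'etale. So $c_1(\cN)=f^*D$ for an integral Weil divisor $D$ on $X$, and
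\[
r\beta_n\,L^d=c_1(\cN)\cdot L^{d-1}=|G|\;D\cdot(-gK_X)^{d-1}.
\]
The last intersection number is positive, and it is an integer because $gK_X$ is Cartier. This is the first inequality in~\eqref{eq:key}. The second is Lemma~\ref{lem:volume}.
\end{proof}

The bound for the multiplicity in~\cite[Lemma~3.1]{AKLN} has the same shape as~\eqref{eq:key}, without the factor $r$. We now adapt the perturbation argument of~\cite{IK95,AKN15,Bae23}.

By~\eqref{eq:ps}, all coordinates of a point of $\cX^n_g$ are positive. So $\phi(x):=x_n/(x_1\cdots x_{n-1})$ is continuous on this compact set. For $2\le q\le n$ put
\[
x^{(q)}:=\left(\frac1{s_1},\ldots,\frac1{s_{n-q}},\frac1{qt_{n-q+1}},\ldots,\frac1{qt_{n-q+1}}\right),\qquad M(q):=q\,\phi(x^{(q)})=\frac{(qt_{n-q+1})^{q-1}}g .
\]

\begin{lemma}\label{lem:optimum}
Let $x$ maximise $\phi$ among the points of $\cX^n_g$ whose last $r$ coordinates are equal. Then $x=x^{(q)}$ for some $q\ge r$.
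\end{lemma}

\begin{proof}
Let $q\ge r\ge2$ be the number of coordinates equal to $x_n$, and put $l:=n-q$. Call $j\le l$ \emph{tight} if equality holds in~\eqref{eq:ps}. If $j$ is tight then $x_j\ge x_1\cdots x_j\ge x_{j+1}+x_{j+2}>x_{j+1}$. Suppose that some index in $\{1,\ldots,l\}$ is not tight, and let $a$ be the least one. Then $a=1$ or $x_{a-1}>x_a$.

Suppose that $a<l$. Let $b$ be the least tight index with $a<b\le l$, or $b:=l$ if there is none. In either case $x_b>x_{b+1}$. Replace $(x_a,x_b)$ by $(x_a+\varepsilon,x_b-\varepsilon)$ for small $\varepsilon>0$. This preserves~\eqref{eq:ordered} and decreases $x_ax_b$. The inequalities~\eqref{eq:ps} are unchanged for $j<a$, remain strict for $a\le j<b$, and improve for $j\ge b$. Since $\phi$ increases, this is a contradiction.

Suppose that $a=l$. Add $q\varepsilon$ to $x_l$ and subtract $\varepsilon$ from each of the last $q$ coordinates. For small $\varepsilon$ of either sign the result lies in $\cX^n_g$, because~\eqref{eq:ps} is automatic for $j>l$. On this segment $\phi$ is a positive multiple of $(x_l+q\varepsilon)^{-1}(x_n-\varepsilon)^{2-q}$. This function is strictly log-convex, so it has no maximum at $\varepsilon=0$. Again we have a contradiction.

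So $1,\ldots,l$ are all tight. Solving these equations in turn, using~\eqref{eq:sylvester}, gives $x_j=1/s_j$ for $j\le l$. Hence $x=x^{(q)}$.
\end{proof}

\begin{lemma}\label{lem:compare}
In case~\eqref{index:small} of Theorem~\ref{main-index}, the maximum of $M$ is $M(n)=(d+1)^dg^{d-1}$. In case~\eqref{index:large} it is $M(3)=9t_{d-1}^2/g$, and it is attained only at $q=3$.
\end{lemma}

\begin{proof}
We always have $gM(2)=2t_{d-1}(t_{d-1}+1)<9t_{d-1}^2=gM(3)$. This settles $d=2$. For $3\le q<n$ and $u:=t_{n-q}$,
\[
\frac{M(q+1)}{M(q)}=\frac{(q+1)^q}{q^{q-1}}\cdot\frac u{(u+1)^{q-1}},
\]
and the right-hand side is decreasing in $u\ge1$. For $q=3$ it is greater than $1$ if $u\le4$, and less than $1$ if $u\ge5$. This settles $d=3$. For $d=4$ and $g=1$ the values $M(3),M(4),M(5)$ are $324,512,625$.

In the remaining cases $t_{d-2}\ge5$ and $t_{d-3}\ge2$. So the ratio is less than $1$ for $q=3$. It is at most $\frac{625}{64}\cdot\frac2{27}<1$ for $q=4$, at most $\frac{7776}{10000}$ for $q=5$, and less than $3(q+1)/2^{q-1}<1$ for $q\ge6$.
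\end{proof}

Proposition~\ref{prop:weights} and Lemma~\ref{lem:optimum} give, for some $q\ge r$,
\begin{equation}\label{eq:chain}
|G|\le r\,\phi(\beta)\le\frac rq\,M(q)\le M(q).
\end{equation}
By Lemma~\ref{lem:compare}, this proves the inequalities in Theorems~\ref{main} and~\ref{main-index}.

\subsection{The case of equality}\label{subsec:equality}
Assume now that we are in case~\eqref{index:large} of Theorem~\ref{main-index}, and that $|G|=9t^2/g$, where $t:=t_{d-1}$. Equality holds throughout~\eqref{eq:key} and~\eqref{eq:chain}. So $r=3$, $k=d-2$, $\beta=x^{(3)}$ and $L^d=9t^2s_1\cdots s_k$.

The Harder--Narasimhan filtration is therefore $0=\cF_0\subset\cF_1\subset\cdots\subset\cF_k\subset T_Y$, where $\cF_j/\cF_{j-1}$ has rank one and degree $1/s_j$. The last quotient $\cN$ has rank two and degree $1/t$. By Lemma~\ref{lem:integral} and~\eqref{eq:sylvester}, the closure $F_j$ of a general leaf of $\cF_j$ satisfies
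\begin{equation}\label{eq:leafdegree}
L^j\cdot F_j\ge s_1\cdots s_j .
\end{equation}

Let $H$ be a Weil divisor with $\cO(H)\cong\det\cN$, and put $a_j:=t/s_j$. By~\eqref{eq:proportional}, and since $\Cl(Y)$ is torsion-free,
\[
L\sim tH,\qquad-K_Y\sim(t/g)H,\qquad\cF_j/\cF_{j-1}\cong\cO(a_jH)\text{ on }Y^\circ .
\]
Moreover $H^d=9/(a_1\cdots a_k)$. The ring $R:=\bigoplus_{m\ge0}H^0(Y,mH)$ is a finitely generated normal domain with $\Proj R=Y$. Give $\cO(H)$ Bott's flat $\cF_k$-connection. Let $R^{j}\subset R$ be the graded subring of sections that are flat along $\cF_j$, so that $R^0=R$.

\begin{lemma}\label{lem:slices}
For $1\le j\le k$ the ring $R^{j-1}$ is a polynomial ring $R^j[y_j]$, where $\deg y_j=a_j$.
\end{lemma}

\begin{proof}
By induction $R=R^{j-1}[y_1,\ldots,y_{j-1}]$. In particular $R^{j-1}$ is finitely generated. For $v\in R^{j-1}$ of degree $m$, the covariant derivative of $v$ along $\cF_j$ is a map $\cF_j/\cF_{j-1}\to\cO(mH)$. We regard it as an element $\xi v\in R$ of degree $m-a_j$.

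As the connection is flat, this map is horizontal along $\cF_{j-1}$ for Bott's connection on $\cF_j/\cF_{j-1}$. A line bundle has at most one $\cF_{j-1}$-connection, because $\Hom(\cF_{j-1},\cO)=0$. So $\xi v\in R^{j-1}$. Thus $\xi$ is a derivation of $R^{j-1}$ of degree $-a_j$. It is locally nilpotent, with kernel $R^j$.

For homogeneous $0\ne v\in R^{j-1}$, let $\delta(v)$ be the largest $b$ with $\xi^bv\ne0$. Then $\delta(v)\le\deg v/a_j$. Suppose that equality holds for some $v$ of positive degree. Then $\xi^{\delta(v)}v$ is a non-zero constant, so a scalar multiple $y_j$ of $\xi^{\delta(v)-1}v$ satisfies $\xi y_j=1$. The slice theorem for locally nilpotent derivations~\cite{Fre17} gives $R^{j-1}=R^j[y_j]$.

Otherwise, looking at a finite set of generators, we find $0<\theta<1$ with $\delta(v)\le\theta\deg v/a_j$ for all homogeneous $v\ne0$. Restrict to the germ of a general leaf of $\cF_j$, and trivialise $\cO(H)$ there by a flat section. The elements of $R^{j-1}$ become functions on the one-dimensional space of leaves of $\cF_{j-1}$ in this germ, and $\xi$ becomes a nowhere vanishing vector field on that space. Hence the elements of degree $m$ span a space of dimension at most $\theta m/a_j+1$ on the germ. Summing over the monomials in $y_1,\ldots,y_{j-1}$ gives
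\[
\dim(R_m|_{F_j})\le\left(\frac\theta{a_1\cdots a_j}+o(1)\right)\frac{m^j}{j!}.
\]
So $L^j\cdot F_j\le\theta s_1\cdots s_j$, which contradicts~\eqref{eq:leafdegree}.
\end{proof}

\begin{lemma}\label{lem:cover}
We have $Y\cong\P(3a_1,\ldots,3a_k,1,1,1)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:slices}, $R=S[y_1,\ldots,y_k]$, where $S:=R^k$ is a normal graded domain of dimension three. The canonical module of $R$ is $\bigoplus_mH^0(Y,K_Y+mH)\cong R(-t/g)$. By~\eqref{eq:sylvester} we have $t/g-\sum a_j=1$, so the canonical module of $S$ is $S(-1)$. In particular the degrees occurring in $S$ have greatest common divisor one.

By Demazure's theorem~\cite{Dem88}, $S=\bigoplus_mH^0(Z,\lfloor mD\rfloor)$ for an ample $\Q$-divisor $D$ on the normal surface $Z:=\Proj S$. Let $\Delta:=\sum_B(1-1/q_B)B$, where $q_B$ is the denominator of the coefficient of the curve $B$ in $D$. Watanabe's description of the canonical module~\cite[Theorem~2.8 and Corollary~2.9]{Wat81} gives $K_Z+\Delta\sim_\Q-D$. Comparing the Hilbert series of $R$ and $S$ gives $D^2=a_1\cdots a_kH^d=9$. The surface $Z$ is rational, since it is dominated by $Y$.

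Suppose that the minimal resolution $Z'$ of $Z$ is not $\P^2$. Then there is a $\P^1$-fibration $\varphi\colon Z'\to\P^1$, and we may assume that its fibre over $\infty$ is general. Let $C\subset Z$ be the image of this fibre. The pullback of $K_Z+\Delta$ to $Z'$ is the sum of $K_{Z'}$ and an effective divisor, so $D\cdot C\le2$.

Regard $\varphi$ as a rational function on $Y$. Since $C$ is not a component of $\Delta$, the polar divisor of $\varphi$ is the prime divisor $C_Y=\Proj\,(S/\mathfrak p)[y_1,\ldots,y_k]$, where $\mathfrak p$ is the ideal of $C$. Its Hilbert series gives $H^{d-1}\cdot C_Y=(D\cdot C)/(a_1\cdots a_k)$. Thus
\[
\deg C_Y=\frac{D\cdot C}{9t}\le\frac2{9t}.
\]
The function $\varphi$ is constant along the leaves of $\cF_k$, so $d\varphi$ is a non-zero map $\cN\to\cO(2C_Y)$. This is impossible, because $\cN$ is semistable of slope $\frac1{2t}>\frac4{9t}$.

Hence $Z=\P^2$. Now $(K_Z+\Delta)^2=9$, with $-(K_Z+\Delta)$ ample, forces $\Delta=0$. So $D$ is an integral divisor of degree three, and $S$ is the third Veronese subring of $\C[u_1,u_2,u_3]$. Therefore $R$ is the third Veronese subring of a polynomial ring with weights $3a_1,\ldots,3a_k,1,1,1$.
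\end{proof}

This proves the first statement of Theorem~\ref{equality}. It remains to identify the group in the Gorenstein case.

\begin{lemma}
If $g=1$ then $X\cong X_{d,1}$.
\end{lemma}

\begin{proof}
Here $d\ge5$, so the sum of the weights $h:=3t$ is even and at least $126$. The graded automorphisms of $\C[y_1,\ldots,y_k,u_1,u_2,u_3]$ that lie over $G$ form an extension of $G$ by $\C^*$. This group is reductive, so we may choose the variables such that it acts linearly. It then preserves each line $\C y_i$ and the span of the $u_i$. Let $\Gamma$ be its subgroup of elements of determinant one. Then $G=\Gamma/\bmu_h$ and $|\Gamma|=h^3$.

The action of $\Gamma$ on $\cO(h)$ is the natural action on $\cO(-K_Y)$. Since $K_X$ is Cartier, stabilisers act trivially on its fibres. In other words, if $\gamma\in\Gamma$ and $\gamma p=\lambda\cdot p$ with $p\ne0$, then $\lambda^h=1$. Apply this to eigenvectors. We find that $\gamma$ acts on $y_i$ by some $\eta_i\in\bmu_{s_i}$, and on $u$ by a matrix $B$ with $B^h=1$. Moreover $\det B=\prod\eta_i^{-1}\in\bmu_t$. As the $s_i$ are pairwise coprime, $B$ determines the $\eta_i$, exactly as in Example~\ref{ex:main}. So we may regard $\Gamma$ as a subgroup of $\GL_3(\C)$ of order $h^3$, with exponent dividing $h$ and determinants in $\bmu_t$.

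We use the classification of finite subgroups of $\GL_3(\C)$~\cite{Bli17}. Suppose that $\Gamma$ is not conjugate to a group of monomial matrices. Then either it is primitive and its image in $\PGL_3(\C)$ has order at most $360$, or it lies in $\GL_1(\C)\times\GL_2(\C)$ and its image in $\PGL_2(\C)$ has order at most $60$. This gives $|\Gamma|\le360h$ or $|\Gamma|\le60h^2$, and both numbers are less than $h^3$. So we may assume that $\Gamma$ is monomial.

Its diagonal subgroup $A'$ lies in $A=\{\zeta\in\bmu_h^3\mid(\zeta_1\zeta_2\zeta_3)^t=1\}$, which has order $h^3/3$. Hence the image of $\Gamma$ in $S_3$ has order $3$ or $6$.

Suppose that it has order $6$. Choose $\gamma\in\Gamma$ with $u_1\mapsto bu_2$ and $u_2\mapsto cu_1$. Then $\gamma^h=1$ gives $(bc)^{h/2}=1$. The same applies to $\gamma\zeta$ for each $\zeta\in A'$, so $(\zeta_1\zeta_2)^{h/2}=1$. Likewise $(\zeta_2\zeta_3)^{h/2}=1$. Since $A$ has odd index in $\bmu_h^3$, these two conditions define a subgroup of index four in $A$. Thus $|\Gamma|\le6h^3/12$, a contradiction.

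So the image has order $3$, and $A'=A$. Choose $\gamma\in\Gamma$ over the cyclic permutation $\sigma$. After multiplying by an element of $A$ we may assume that $\det\gamma=1$, that is, the product of the three non-zero entries of $\gamma$ is $1$. Then $\gamma$ is conjugate to $\sigma$ by a diagonal matrix. Hence $\Gamma$ is conjugate to $A\rtimes\langle\sigma\rangle$.
\end{proof}

This completes the proofs of Theorem~\ref{equality} and Theorem~\ref{main}.\qed

\begin{thebibliography}{GKKP11}
\bibitem[AD14]{AD14} C.~Araujo and S.~Druel, \emph{On Fano foliations 2}, arXiv:1404.4628.
\bibitem[AKLN21]{AKLN} G.~Averkov, A.~Kasprzyk, M.~Lehmann, and B.~Nill, \emph{Sharp bounds on fake weighted projective spaces with canonical singularities}, arXiv preprint, May 2021.
\bibitem[AKN15]{AKN15} G.~Averkov, J.~Kr\"umpelmann, and B.~Nill, \emph{Largest integral simplices with one interior integral point: solution of Hensley's conjecture and related results}, Adv. Math. \textbf{274} (2015), 118--166.
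\bibitem[Ave12]{Ave12} G.~Averkov, \emph{On the size of lattice simplices with a single interior lattice point}, SIAM J. Discrete Math. \textbf{26} (2012), 515--526.
\bibitem[B\"au23]{Bae23} A.~B\"auerle, \emph{Sharp volume and multiplicity bounds for Fano simplices}, arXiv:2308.12719.
\bibitem[Bli17]{Bli17} H.~F. Blichfeldt, \emph{Finite collineation groups}, University of Chicago Press, 1917.
\bibitem[BM16]{BM16} F.~Bogomolov and M.~McQuillan, \emph{Rational curves on foliated varieties}, Foliation theory in algebraic geometry, Springer, 2016, 21--51.
\bibitem[Bos01]{Bos01} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001), 161--221.
\bibitem[Bra21]{Bra21} L.~Braun, \emph{The local fundamental group of a Kawamata log terminal singularity is finite}, Invent. Math. \textbf{226} (2021), 845--896.
\bibitem[BY26]{BY26} P.~Bie and Z.~Yu, \emph{Sharp anticanonical volume bounds for Gorenstein Fano fourfolds of Picard number one}, arXiv:2610.09419.
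\bibitem[Dem88]{Dem88} M.~Demazure, \emph{Anneaux gradu\'es normaux}, Introduction \`a la th\'eorie des singularit\'es II, Hermann, 1988, 35--68.
\bibitem[Fre17]{Fre17} G.~Freudenburg, \emph{Algebraic theory of locally nilpotent derivations}, 2nd ed., Springer, 2017.
\bibitem[GKKP11]{GKKP11} D.~Greb, S.~Kebekus, S.~J. Kov\'acs, and T.~Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES \textbf{114} (2011), 87--169.
\bibitem[HL10]{HL10} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.
\bibitem[HMX14]{HMX14} C.~D. Hacon, J.~McKernan, and C.~Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. \textbf{180} (2014), 523--571.
\bibitem[IK95]{IK95} O.~Izhboldin and L.~Kurliandchik, \emph{Unit fractions}, Amer. Math. Soc. Transl. Ser.~2 \textbf{166} (1995), 193--200.
\bibitem[JLL25]{JLL25} C.~Jiang, H.~Liu, and J.~Liu, \emph{Optimal upper bound for degrees of canonical Fano threefolds of Picard number one}, arXiv:2501.16632.
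\bibitem[LL23]{LL23} H.~Liu and J.~Liu, \emph{Kawamata--Miyaoka type inequality for $\Q$-Fano varieties with canonical singularities}, arXiv:2308.10440.
\bibitem[LZ26]{LZ26} K.~Lyu and K.~Zhang, \emph{Quantized volume comparison for Fano manifolds, II}, arXiv:2608.17397.
\bibitem[MOA11]{MOA11} A.~W. Marshall, I.~Olkin, and B.~C. Arnold, \emph{Inequalities: theory of majorization and its applications}, 2nd ed., Springer, 2011.
\bibitem[MZ88]{MZ88} M.~Miyanishi and D.-Q. Zhang, \emph{Gorenstein log del Pezzo surfaces of rank one}, J. Algebra \textbf{118} (1988), 63--84.
\bibitem[Sei66]{Sei66} A.~Seidenberg, \emph{Derivations and integral closure}, Pacific J. Math. \textbf{16} (1966), 167--173.
\bibitem[Wat81]{Wat81} K.-i. Watanabe, \emph{Some remarks concerning Demazure's construction of normal graded rings}, Nagoya Math. J. \textbf{83} (1981), 203--211.
\bibitem[Zha06]{Zha06} Q.~Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. \textbf{590} (2006), 131--142.
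\end{thebibliography}
\end{document}
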